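\documentclass[11pt]{amsproc}

\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\sgn}{\operatorname{sgn}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Bernstein inequalities for hyperbolic crosses]
{Bernstein inequalities for hyperbolic cross polynomials\\
in $L_1$ and in quasi-Banach function spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


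\begin{abstract}
We determine the order of the constant in the $L_1$ Bernstein inequality for trigonometric polynomials with frequencies in a hyperbolic cross of size $N$. For the mixed derivative of order $r>0$, this order is $N^r$ in every dimension $d$. Thus the factor $(\log N)^{d-1}$, which is necessary in the uniform norm, is absent in $L_1$. This solves the first of the outstanding open problems listed by D\~ung, Temlyakov, and Ullrich. The same estimate is proved in $L_p$ for $0<p<1$ and $r>1/p-1$, and in a class of quasi-Banach lattices, for general multipliers and anisotropic crosses.
\end{abstract}

\maketitle

\section{Introduction}

For a trigonometric polynomial $T$ of one variable and of degree at most $N$, the Bernstein inequality $\|T'\|_p\le N\|T\|_p$ has the same form for all $0<p\le\infty$, see~\cite{Ar81}. For mixed derivatives on $\T^d=\R^d/2\pi\Z^d$, the role of the degree is played by the size of the hyperbolic cross
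$$
\Gamma(N)=\Big\{k\in\Z^d\,:\,\prod_{j=1}^d\bar k_j\le N\Big\},\qquad \bar k_j=\max\{1,|k_j|\}.
$$
Let $\cT(N)$ be the space of polynomials with spectrum in $\Gamma(N)$. For $r>0$ and $\alpha\in\R^d$, put
$$
T^{(r,\alpha)}(x)=\sum_k\Big(\prod_{j=1}^d \bar k_j^{\,r}\,e^{\frac{i\pi}2\alpha_j\sgn k_j}\Big)\widehat T(k)e^{i(k,x)},
\qquad
B_p(N)=\sup_{0\ne T\in\cT(N)}\frac{\|T^{(r,\alpha)}\|_p}{\|T\|_p}.
$$
It has been known since the 1960s that, for $N\ge2$,
\begin{equation}\label{known}
B_p(N)\asymp
\begin{cases}
N^r, & 1<p<\infty,\\
N^r(\log N)^{d-1}, & p=\infty,
\end{cases}
\end{equation}
see~\cite{Ba60}, \cite{Mi62}, \cite{Te64}, and~\cite[\S~2.4]{DTU}. For $p=1$, the classical methods give only
\begin{equation}\label{gap}
N^r\lesssim B_1(N)\lesssim N^r(\log N)^{d-1}.
\end{equation}
The following question is Outstanding Open Problem~1.1 in~\cite{DTU}.

\smallskip

\noindent{\it Which form does the Bernstein inequality for hyperbolic cross polynomials take in~$L_1$?}

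\smallskip

\noindent We show that the lower bound in~\eqref{gap} is the true order. More generally, in any dimension,
\begin{equation}\label{answer}
B_p(N)\asymp N^r\qquad\text{for}\quad 0<p\le1,\quad r>\tfrac1p-1.
\end{equation}

For $d\ge2$, this cannot be obtained by writing the derivative as a convolution with a measure and estimating the total variation. Such a proof would also apply to $p=\infty$ and contradict~\eqref{known}. We start instead from the idea of Kolomoitsev and Tikhonov~\cite{KT24}. By Taylor's formula, a Bernstein inequality in a quasi-Banach lattice makes the local oscillation of a polynomial a small multiple of its norm. This term is absorbed, and the norm is then controlled by the \emph{small} values of the polynomial on each cell. In~\cite{KT24} this yields Marcinkiewicz--Zygmund inequalities.

We run this argument in a lattice of $\ell_2$-valued functions, where only the Bernstein inequality for individual dyadic blocks is needed. The cells are rectangles of all shapes, and the oscillation is taken modulo functions that are polynomial in one of the variables. In place of local minima, we construct local means that do not see the set where $|T|$ is large but keep their cancellation and orthogonality in every variable. This construction is the main new step.

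{\it Notations.} Functions and sets on $\T^d$ are identified with periodic functions and sets in $\R^d$. By $|\Omega|$ we denote the Lebesgue measure of $\Omega\subset\T^d$, and by $\chi_\Omega$ its characteristic function. We put $[d]=\{1,\dots,d\}$ and $J=[-\frac12,\frac12]$. For $A\subset[d]$, a point of $J^A$ is regarded as a vector in $\R^d$ whose coordinates outside $A$ are zero. For $s\in\Z_+^d$, let $|s|_1=s_1+\dots+s_d$ and
$$
2^{\pm s}y=(2^{\pm s_i}y_i)_{i=1}^d,\qquad R_s(x)=x+2^{-s}J^d,\qquad \rho_s(y)=\prod_{i=1}^d(1+2^{s_i}|y_i|).
$$
The operator $m(D)$ multiplies the $k$th Fourier coefficient by $m(k)$.

Let $\cM^{(i)}g(x)$ be the larger of $|g(x)|$ and the uncentered Hardy--Littlewood maximal function of $g$ in the $i$th variable. We set
$$
\cM=\cM^{(1)}\cdots\cM^{(d)},\qquad \cM_\nu g=\big(\cM(|g|^\nu)\big)^{1/\nu}.
$$
The operator $\cM$ is bounded in $L_2(\T^d)$, and $\cM g(x)$ dominates the mean of $|g|$ over every axis-parallel rectangle containing $x$, of any dimension from $0$ to $d$. For $\lambda>0$, we write
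$$
\Psi_f(\lambda)=\frac1{\lambda^2}\int_{\T^d}\min\{|f|,\lambda\}^2
=|\{|f|>\lambda\}|+\frac1{\lambda^2}\int_{\{|f|\le\lambda\}}|f|^2.
$$
The constants in $\lesssim$ and $\asymp$ may depend on fixed parameters, but not on the functions and sets involved, nor on $N$, $\Lambda$, $s$, or $\lambda$. Dependence on $\e$ is always shown.

{\it Structure of the paper.} Section~\ref{sec2} contains the construction of the local means and the resulting square function estimate. In Section~\ref{sec3} we derive from it a general Bernstein-type inequality in quasi-Banach lattices. Relation~\eqref{answer} is obtained in Section~\ref{sec4}, which also contains historical notes. Section~\ref{sec5} gives applications to Littlewood--Paley inequalities and inverse theorems of approximation. Two standard maximal inequalities are collected in the Appendix.

\section{Square functions with a threshold}\label{sec2}

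\subsection{Local means and local oscillations}

Fix an even integer $M\ge2$ and $q\in(1,2]$, and let $q'=q/(q-1)$. Let $\kappa$ be the $M$th derivative of a nonzero, nonnegative, even $C^\infty$ function supported in $[-\frac14,\frac14]$. Then $\kappa$ is orthogonal to all polynomials of degree less than $M$, and
\begin{equation}\label{taub}
\widehat\kappa(\xi)=\int_\R\kappa(z)e^{-i\xi z}dz\ne0\qquad\text{for}\quad 0<|\xi|\le4.
\end{equation}
Put $\kappa^\otimes(y)=\kappa(y_1)\cdots\kappa(y_d)$.

Let $E_i$ be the orthogonal projection of $L_2(J)$ onto the polynomials of degree less than $M$, acting in the variable $y_i$. These projections commute and are bounded in all $L_w$, $1\le w\le\infty$. Set $Q=\prod_{i=1}^d(I-E_i)$. The local means and the local oscillations of $f\in C(\T^d)$ are
$$
K_sf(x)=\int_{J^d}f(x+2^{-s}y)\kappa^\otimes(y)\,dy,\qquad
O_sf(x)=\big\|Q[f(x+2^{-s}\,\cdot\,)]\big\|_{L_q(J^d)}.
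$$
The operator $Q$ is symmetric. Hence, if $\psi\in L_{q'}(J^d)$ and $E_i\psi=0$ for all $i$, then
\begin{equation}\label{holder}
\Big|\int_{J^d}f(x+2^{-s}y)\psi(y)\,dy\Big|\le\|\psi\|_{L_{q'}(J^d)}\,O_sf(x).
\end{equation}
In particular, $|K_sf|\lesssim O_sf$.

If $b\in C^\infty(\R)$ is supported in $J$ and $\int b=0$, then $|\widehat b(\xi)|\lesssim\min\{|\xi|,|\xi|^{-1}\}$. So Parseval's identity gives
\begin{equation}\label{bessel}
\sum_{j=0}^\infty\int_{\T^d}\Big|\int_Jb(z)g(x+2^{-j}ze_i)\,dz\Big|^2dx\lesssim\|g\|_2^2,
\end{equation}
where $e_i$ is the $i$th coordinate vector.

The square function $(\sum_s|K_sf|^2)^{1/2}$ is not bounded in $L_1$. The main result of this section says that it becomes bounded, in all $L_p$ with $0<p<2$, once an arbitrarily small multiple of the oscillation is subtracted from each term. For $\e>0$, define
$$
K_s^\e f=\big(|K_sf|-\e\,O_sf\big)_+,\qquad S_\e f=\Big(\sum_{s\in\Z_+^d}(K_s^\e f)^2\Big)^{1/2}.
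$$

\begin{theorem}\label{thS}
For every $\e>0$ there is a constant $C_\e$ such that, for all $f\in C(\T^d)$ and $\lambda>0$,
\begin{equation*}
|\{S_\e f>\lambda\}|\le C_\e\Psi_f(\lambda).
\end{equation*}
\end{theorem}

The proof requires two auxiliary results.

\subsection{Kernels avoiding a given set}

The first result restores the vanishing moments of a function on a cube without changing the function on a prescribed set. For $U\subset[d]$, let $\mu_U$ denote integration over $J^U$ in the variables $y_i$, $i\in U$. In particular, $\mu_\emptyset$ is the identity.

\begin{lemma}\label{lefill}
There is $\eta=\eta(d,M,q)\in(0,1)$ with the following property. Let $\emptyset\ne B\subset[d]$, let $Z\subset J^B$ be a Borel set, and let
$$
G=\big\{y\in J^B\,:\,\mu_U\chi_Z(y)<\eta^{\#U}\ \text{for all}\ U\subset B\big\},
$$
so that $G\cap Z=\emptyset$. If $\psi\in L_{q'}(J^B)$ vanishes outside $G$, then there is a function $u$ vanishing outside $G$ such that $E_i(\psi+u)=0$ for all $i\in B$ and
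\begin{equation*}
\|u\|_{L_w(J^B)}\lesssim\sum_{i\in B}\|E_i\psi\|_{L_w(J^B)}\qquad\text{for both}\quad w=2\ \text{and}\ w=q'.
\end{equation*}
\end{lemma}

\begin{proof}
Let $y\in G$ and $i\in B$, and let $y'$ differ from $y$ only in the $i$th coordinate. If $y'\notin G$, then $\mu_U\chi_Z(y')\ge\eta^{\#U}$ for some $U$. Here $i\notin U$, since otherwise $\mu_U\chi_Z(y')=\mu_U\chi_Z(y)$. For a given $U$, Chebyshev's inequality bounds the measure of such values of $y_i'$ by
$$
\eta^{-\#U}\mu_{U\cup\{i\}}\chi_Z(y)<\eta.
$$
Thus, on each coordinate line meeting $G$, the complement of $G$ has measure at most $2^d\eta$.

By a $U$-section we mean a subset of $J^B$ obtained by fixing the coordinates outside $U$. Start from a point of $G$ and replace its coordinates in $U$, one at a time, by independent uniform random points of $J$. At each step the probability of leaving $G$ is at most $2^d\eta$. Therefore, on each $U$-section meeting $G$, the complement of $G$ has measure at most $d2^d\eta$.

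Put $E_U=\prod_{i\in U}E_i$ and
$$
P=I-\prod_{i\in B}(I-E_i)=\sum_{\emptyset\ne U\subset B}(-1)^{\#U-1}E_U.
$$
Then $P^2=P$ and $E_UP=E_U$ for $U\neq\emptyset$. Let $g$ vanish outside $G$. The function $E_Ug$ is zero on the $U$-sections that miss $G$. On each of the other $U$-sections it is a polynomial of bounded degree, so its uniform norm there is at most a constant times its $L_w$ norm. Hence, for $w\in\{2,q'\}$,
$$
\|(1-\chi_G)E_Ug\|_w\lesssim\eta^{1/q'}\|E_Ug\|_w\lesssim\eta^{1/q'}\|Pg\|_w,
$$
with constants independent of $\eta$. Summing over $U$ and taking $\eta$ small, we get
\begin{equation}\label{contr}
\big\|P[(1-\chi_G)Pg]\big\|_w\le\tfrac12\|Pg\|_w.
\end{equation}

Now let $g_0=\psi$ and $g_{n+1}=g_n-\chi_GPg_n$. All these functions vanish outside $G$, and $Pg_{n+1}=P[(1-\chi_G)Pg_n]$. By~\eqref{contr}, $\|Pg_n\|_w\le2^{-n}\|P\psi\|_w$. Therefore, the series
\begin{equation}\label{series}
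u=-\sum_{n=0}^\infty\chi_GPg_n
\end{equation}
converges absolutely almost everywhere and in $L_w$, and
$$
\|u\|_w\le2\|P\psi\|_w\lesssim\sum_{i\in B}\|E_i\psi\|_w.
$$
Finally, $P(\psi+u)=\lim Pg_n=0$, and it remains to use $E_i=E_iP$.
\end{proof}

We put $u=0$ at the points where~\eqref{series} does not converge absolutely. With this convention, if $\chi_Z$ and $\psi$ are Borel functions of $y$ and of a parameter $x$, then so is $u$.

\begin{proposition}\label{prker}
Let $\Omega\subset\T^d$ be a Borel set. There exist a Borel set $\Omega_0\supset\Omega$ with $|\Omega_0|\lesssim|\Omega|$ and Borel functions $\psi_s$ on $\T^d\times J^d$, $s\in\Z_+^d$, with the following properties:

\smallskip

\noindent{\rm (A)} $E_i\psi_s(x,\cdot)=0$ for all $i\in[d]$ and $x\in\T^d$.

\smallskip

\noindent{\rm (B)} $\|\psi_s(x,\cdot)-\kappa^\otimes\|_{L_{q'}(J^d)}\lesssim\big(\cM\chi_{\Omega_0}(x)\big)^{1/q'}$ for all $x\in\T^d$.

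\smallskip

\noindent{\rm (C)} If $f\in C(\T^d)$ and $|f|\le\lambda$ outside $\Omega$, then
$$
\sum_{s\in\Z_+^d}\int_{\T^d}\Big|\int_{J^d}f(x+2^{-s}y)\psi_s(x,y)\,dy\Big|^2dx\lesssim\lambda^2|\Omega|+\int_{\T^d\setminus\Omega}|f|^2.
$$
\end{proposition}

\begin{proof}
With $\eta$ from Lemma~\ref{lefill}, define
$$
\Omega_d=\Omega,\qquad \Omega_{j-1}=\{\cM\chi_{\Omega_j}\ge\eta^d\},\quad j=d,\dots,1.
$$
Then $\Omega_d\subset\dots\subset\Omega_0$, and $|\Omega_0|\lesssim|\Omega|$ because $\cM$ is bounded in $L_2$.

Fix $s$. For a function $g(x,y)$ that does not depend on $y_i$, put
$$
W_ig(x,y)=\kappa(y_i)\,g(x+2^{-s_i}y_ie_i,\,y),\qquad W_U=\prod_{i\in U}W_i.
$$
The operator $W_i$ commutes with $W_l$ and $E_l$ for $l\ne i$.

\smallskip

{\it Step 1. Construction.} Let $u_\emptyset(x)=1-\chi_{\Omega_0}(x)$. By induction on $\#A$, we define Borel functions $u_A$ on $\T^d\times J^A$, $A\subset[d]$, with $\sup_x\|u_A(x,\cdot)\|_{L_{q'}(J^A)}<\infty$, such that
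\begin{itemize}
\item[$1)$] $u_A$ depends on $s$ only through $s_A=(s_i)_{i\in A}$;
\item[$2)$] $u_A(x,y)=0$ whenever $x+2^{-s}y\in\Omega_{\#A}$;
\item[$3)$] $E_i(u_A+W_iu_{A\setminus\{i\}})=0$ for all $i\in A$.
\end{itemize}
Identities such as $3)$ are understood for every $x$ and almost every $y$.

Let $\#B=j\ge1$, and suppose that $u_A$ has been defined for all proper subsets $A$ of $B$. Put
$$
h_B=\sum_{A\subsetneq B}W_{B\setminus A}u_A.
$$
Take $i\in B$ and pair each proper subset $A$ of $B\setminus\{i\}$ with $A\cup\{i\}$. By $3)$,
\begin{equation}\label{cancel}
\begin{split}
E_ih_B&=E_iW_iu_{B\setminus\{i\}}+\sum_{A\subsetneq B\setminus\{i\}}W_{B\setminus(A\cup\{i\})}E_i\big(W_iu_A+u_{A\cup\{i\}}\big)\\
&=E_iW_iu_{B\setminus\{i\}}.
\end{split}
\end{equation}

Fix $x$, let $Z=\{y\in J^B:x+2^{-s}y\in\Omega_j\}$, and let $G$ be the corresponding set in Lemma~\ref{lefill}. If $h_B(x,y)\ne0$, then $x+2^{-s}y\notin\Omega_{j-1}$ by $2)$, and hence
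$$
\mu_U\chi_Z(y)\le\cM\chi_{\Omega_j}(x+2^{-s}y)<\eta^d\le\eta^{\#U}\qquad\text{for all}\quad U\subset B.
$$
Thus $h_B(x,\cdot)$ vanishes outside $G$. Let $u_B(x,\cdot)$ be the function~\eqref{series} built from $\psi=h_B(x,\cdot)$. Property $1)$ holds since $Z$ and $h_B$ involve only $s_B$. Property $2)$ holds since $G\cap Z=\emptyset$. Property $3)$ follows from~\eqref{cancel}. This completes the induction.

We set
$$
\psi_s=h_{[d]}+u_{[d]}=\sum_{A\subset[d]}W_{[d]\setminus A}u_A.
$$
Assertion (A) holds by the choice of $u_{[d]}$.

\smallskip

{\it Step 2. Size of the corrections.} Let $\tilde u_\emptyset=-\chi_{\Omega_0}$, and let $\tilde u_A=u_A$ for $A\ne\emptyset$. Since $E_iW_i1=0$, we have $E_iW_iu_\emptyset=E_iW_i\tilde u_\emptyset$. So Lemma~\ref{lefill} and~\eqref{cancel} give, for $B\neq\emptyset$, every $x$, and $w\in\{2,q'\}$,
\begin{equation}\label{rec}
\|\tilde u_B(x,\cdot)\|_{L_w(J^B)}\lesssim\sum_{i\in B}\big\|E_iW_i\tilde u_{B\setminus\{i\}}(x,\cdot)\big\|_{L_w(J^B)}.
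\end{equation}
For $w=q'$, we use only the boundedness of $E_i$ and $\kappa$, and obtain by induction
$$
\|\tilde u_B(x,\cdot)\|^{q'}_{L_{q'}(J^B)}\lesssim\int_{J^B}\chi_{\Omega_0}(x+2^{-s}y)\,dy.
$$
As $\psi_s-\kappa^\otimes=\sum_AW_{[d]\setminus A}\tilde u_A$, it follows that
$$
\|\psi_s(x,\cdot)-\kappa^\otimes\|^{q'}_{L_{q'}(J^d)}\lesssim\int_{J^d}\chi_{\Omega_0}(x+2^{-s}y)\,dy\le\cM\chi_{\Omega_0}(x).
$$
This is (B).

For $w=2$, let $\pi_0,\dots,\pi_{M-1}$ be the real orthonormal polynomials on $J$. If $g$ depends neither on $y_i$ nor on $s_i$, then
$$
E_iW_ig(x,y)=\sum_{l=0}^{M-1}\pi_l(y_i)\int_J\kappa(z)\pi_l(z)\,g(x+2^{-s_i}ze_i,y)\,dz.
$$
Each function $\kappa\pi_l$ has zero integral. Hence~\eqref{bessel} yields $\sum_{s_i}\|E_iW_ig\|_2^2\lesssim\|g\|_2^2$, where the norms are taken in both $x$ and $y$. By $1)$, this applies to $g=\tilde u_{B\setminus\{i\}}$. We square~\eqref{rec}, integrate in $x$, and sum the $i$th term first over $s_i$ and then over $s_{B\setminus\{i\}}$. Induction on $\#B$ gives
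\begin{equation}\label{carl}
\sum_{s_B\in\Z_+^B}\|\tilde u_B\|^2_{L_2(\T^d\times J^B)}\lesssim\|\tilde u_\emptyset\|_2^2=|\Omega_0|\lesssim|\Omega|.
\end{equation}

\smallskip

{\it Step 3. Proof of {\rm (C)}.} For $A\subset[d]$ and $y\in J^A$, put
$$
f_A(x,y)=f(x+2^{-s}y)\,u_A(x,y).
$$
This function depends on $s$ only through $s_A$. The term $W_{[d]\setminus A}u_A$ contributes to the inner integral in (C) the quantity
$$
F_{A,s}(x)=\int_{J^A}\int_{J^{[d]\setminus A}}f_A(x+2^{-s}z,y)\prod_{i\notin A}\kappa(z_i)\,dz\,dy.
$$
By the Cauchy--Schwarz inequality in $y$, and by~\eqref{bessel} applied in each variable outside $A$,
$$
\sum_{s_{[d]\setminus A}}\|F_{A,s}\|_2^2\lesssim\|f_A\|^2_{L_2(\T^d\times J^A)}.
$$
If $A=\emptyset$, the right-hand side is at most $\int_{\T^d\setminus\Omega}|f|^2$. If $A\ne\emptyset$, then $|f_A|\le\lambda|u_A|$ by $2)$, and the sum over $s_A$ is $\lesssim\lambda^2|\Omega|$ by~\eqref{carl}. Adding these $2^d$ estimates, we get (C).
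\end{proof}

\begin{proof}[Proof of Theorem~\ref{thS}]
Apply Proposition~\ref{prker} to $\Omega=\{|f|>\lambda\}$, and put
$$
\widetilde K_sf(x)=\int_{J^d}f(x+2^{-s}y)\psi_s(x,y)\,dy.
$$
By (A), inequality~\eqref{holder} applies to $\psi_s(x,\cdot)-\kappa^\otimes$. Together with (B), it gives
$$
|K_sf-\widetilde K_sf|\le C(\cM\chi_{\Omega_0})^{1/q'}O_sf.
$$
Therefore, $K_s^\e f\le|\widetilde K_sf|$ for all $s$ outside the set $\Omega'=\{\cM\chi_{\Omega_0}>(\e/C)^{q'}\}$, and $|\Omega'|\lesssim\e^{-2q'}|\Omega|$. By Chebyshev's inequality and (C),
$$
|\{S_\e f>\lambda\}|\le|\Omega'|+\frac1{\lambda^2}\sum_s\|\widetilde K_sf\|_2^2\le C_\e\Psi_f(\lambda).
$$
\end{proof}

\section{General Bernstein-type inequalities in quasi-Banach lattices}\label{sec3}

Let $X$ be a quasi-Banach space of measurable functions on $\T^d$ that contains $L_\infty$. We assume that $X$ is a lattice, that is, $|g|\le|f|$ implies $\|g\|_X\le\|f\|_X$, where $\|f\|_X=\infty$ for $f\notin X$. We write $\|(f_j)\|_{X(\ell_2)}=\|(\sum_j|f_j|^2)^{1/2}\|_X$.

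\begin{definition}\label{defX}
Let $0<\nu\le1$. The lattice $X$ is called \emph{$\nu$-admissible} if
\begin{itemize}
\item[(X1)] $\|(\cM_\nu f_j)\|_{X(\ell_2)}\lesssim\|(f_j)\|_{X(\ell_2)}$ for all finite families of bounded Borel functions $f_j$;
\item[(X2)] for every $c>0$ there is $C>0$ such that $\|g\|_X\le C\|f\|_X$ whenever $|\{|g|>\lambda\}|\le c\,\Psi_f(\lambda)$ for all $\lambda>0$.
\end{itemize}
\end{definition}

As we will see in Section~\ref{sec4}, the space $L_p$ is $\nu$-admissible for $\nu<p<2$. Note that, by (X2), equimeasurable functions have equivalent quasi-norms in $X$.

\begin{theorem}\label{thX}
Let $X$ be $\nu$-admissible and let $r_1,\dots,r_d>\frac1\nu-1$. Suppose that $m\in C^\infty(\R^d)$ satisfies
\begin{equation}\label{symb}
|\partial^\gamma m(\xi)|\le C_\gamma\prod_{i=1}^d(1+|\xi_i|)^{r_i-\gamma_i},\qquad\gamma\in\Z_+^d.
\end{equation}
Then, for every $\Lambda\ge1$ and every trigonometric polynomial $T$ with spectrum in $\{k\in\Z^d:\prod_i\bar k_i^{\,r_i}\le\Lambda\}$,
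\begin{equation*}
\|m(D)T\|_X\le C\Lambda\|T\|_X,
\end{equation*}
where $C$ depends only on $X$, $d$, $\nu$, $r_1,\dots,r_d$, and the constants $C_\gamma$.
\end{theorem}

In the rest of this section, the parameters $q\in(1,2]$ and $M$ of Section~\ref{sec2} are chosen so that
\begin{equation}\label{param}
\beta:=\frac1\nu-\frac1q<r_i<M,\qquad i=1,\dots,d.
\end{equation}
Let $\vp\in C^\infty(\R)$ be an even function supported in $\{\frac12\le|\xi|\le2\}$ such that $\sum_{j\in\Z}\vp(2^{-j}\xi)=1$ for $\xi\ne0$. Put $\vp_j=\vp(2^{-j}\,\cdot\,)$ for $j\ge1$, $\vp_0=1-\sum_{j\ge1}\vp_j$, and
$$
\vp_s(\xi)=\prod_{i=1}^d\vp_{s_i}(\xi_i),\qquad\delta_sf=\vp_s(D)f,\qquad w_s=2^{r_1s_1+\dots+r_ds_d}.
$$
We first work with the class $\cT^0$ of trigonometric polynomials all of whose frequencies satisfy $k_1\cdots k_d\ne0$. On nonzero integers $\vp_0=\vp$, so on $\cT^0$ the operator $\delta_s$ has the multiplier $\prod_i\vp(2^{-s_i}k_i)$. The quantity to be absorbed is
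$$
[f]_X=\|(w_s\delta_sf)\|_{X(\ell_2)},
$$
which is finite for every $f\in\cT^0$.

\subsection{Estimates of local oscillations}

Here we combine Taylor's formula with the Bernstein inequality for dyadic blocks.

\begin{lemma}\label{leosc}
For every $f\in\cT^0$ there are nonnegative functions $\Phi_s$ on $\T^d$ such that $\|(w_s\Phi_s)\|_{X(\ell_2)}\lesssim[f]_X$ and
\begin{equation}\label{osc}
O_sf(y)\lesssim\rho_s(x-y)^{1/\nu}\,\Phi_s(x),\qquad x,y\in\R^d,\quad s\in\Z_+^d.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s,\sigma\in\Z_+^d$, and put $g=\delta_\sigma f$ and $H_\sigma=\cM_\nu\cM_\nu g$. Let $\gamma_i=M$ if $\sigma_i\le s_i$, and $\gamma_i=0$ otherwise. Set $h=2^{-(\sigma,\gamma)}\partial^\gamma g$. By Lemma~\ref{lepeetre}(B), $|h|\lesssim\cM_\nu g$, and hence $\cM_\nu h\lesssim H_\sigma$.

Taylor's formula gives $\|(I-E_i)F\|_{L_q(J^d)}\lesssim\|\partial_i^MF\|_{L_q(J^d)}$. We use this in the variables with $\gamma_i=M$, and the boundedness of $I-E_i$ in the others. Since operators acting in different variables commute, we obtain
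\begin{equation}\label{taylor}
O_sg(y)\lesssim\prod_{i:\,\sigma_i\le s_i}2^{M(\sigma_i-s_i)}\Big(\int_{J^d}|h(y+2^{-s}z)|^qdz\Big)^{1/q}.
\end{equation}

Write $\rho=\rho_s(x-y)$. The point $x$ and the rectangle $R_s(y)$ lie in a rectangle with sides $2^{-s_i}+|x_i-y_i|$. This fact and Lemma~\ref{lepeetre}(A) imply
$$
\int_{J^d}|h(y+2^{-s}z)|^\nu dz\lesssim\rho\,H_\sigma(x)^\nu,\qquad
\max_{R_s(y)}|h|\lesssim\Big(\rho\prod_{i=1}^d2^{(\sigma_i-s_i)_+}\Big)^{1/\nu}H_\sigma(x).
$$
Inserting $|h|^q\le|h|^\nu\max_{R_s(y)}|h|^{q-\nu}$ into~\eqref{taylor}, we get
$$
O_sg(y)\lesssim\rho^{1/\nu}H_\sigma(x)\prod_{i=1}^d\omega(\sigma_i-s_i),\qquad
\omega(j)=\begin{cases}2^{Mj},&j\le0,\\2^{\beta j},&j>0.\end{cases}
$$
As $f=\sum_\sigma\delta_\sigma f$, inequality~\eqref{osc} holds with $\Phi_s=\sum_\sigma H_\sigma\prod_i\omega(\sigma_i-s_i)$.

By~\eqref{param}, $\sum_{j\in\Z}2^{-r_ij}\omega(j)<\infty$ for each $i$. Therefore, Young's inequality for sequences gives the pointwise bound
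$$
\sum_s(w_s\Phi_s)^2\lesssim\sum_\sigma(w_\sigma H_\sigma)^2.
$$
Two applications of (X1) complete the proof.
\end{proof}

\subsection{Absorption of the oscillations}

\begin{proposition}\label{prabs}
Let $f\in\cT^0$, and suppose that $\delta_sf=0$ whenever $w_s>\Lambda$. Then
$$
[f]_X\lesssim\Lambda\|f\|_X.
$$
\end{proposition}

\begin{proof}
The operator $K_s$ has the multiplier $\prod_i\widehat\kappa(2^{-s_i}k_i)$. By~\eqref{taub}, the function $\prod_i\vp(\xi_i)/\widehat\kappa(\xi_i)$ is smooth and compactly supported. If $\theta$ is its inverse Fourier transform, then
$$
\delta_sf(x)=\int_{\R^d}\theta(z)\,K_sf(x-2^{-s}z)\,dz.
$$
Let $0<\e<1$. Since $K_s^\e f\le|K_sf|\lesssim O_sf$, we have
$$
|K_sf|\le\e\,O_sf+K_s^\e f\lesssim\e\,O_sf+(O_sf)^{1-\nu}(K_s^\e f)^\nu.
$$
Using~\eqref{osc} and the rapid decay of $\theta$, we obtain
\begin{equation*}
\begin{split}
|\delta_sf(x)|&\lesssim\e\Phi_s(x)+\Phi_s(x)^{1-\nu}\int_{\R^d}\frac{K_s^\e f(x-2^{-s}z)^\nu}{\prod_i(1+|z_i|)^2}\,dz\\
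&\lesssim\e\Phi_s(x)+\Phi_s(x)^{1-\nu}\big(\cM_\nu K_s^\e f(x)\big)^\nu\\
&\lesssim\e\Phi_s(x)+\e^{1-1/\nu}\cM_\nu K_s^\e f(x).
\end{split}
\end{equation*}
We multiply this by $w_s$ and take the $X(\ell_2)$ quasi-norm over the finite set of $s$ with $w_s\le\Lambda$. Lemma~\ref{leosc} and (X1) yield
$$
[f]_X\le C\e[f]_X+C\e^{1-1/\nu}\Lambda\|S_\e f\|_X,
$$
where $C\ge1$ does not depend on $\e$. With $\e=1/(2C)$, the first term on the right is absorbed. Finally, $\|S_\e f\|_X\lesssim\|f\|_X$ for this fixed $\e$, by Theorem~\ref{thS} and (X2).
\end{proof}

It remains to pass from $[f]_X$ back to the quasi-norm of $X$. For $X=L_p$, the next lemma is a standard fact from the theory of product Hardy spaces. We include the short proof.

\begin{lemma}\label{lesyn}
If $m$ satisfies~\eqref{symb}, then $\|m(D)f\|_X\lesssim[f]_X$ for all $f\in\cT^0$.
\end{lemma}

\begin{proof}
Let $\tilde\vp\in C^\infty(\R)$ be supported in $\{\frac14\le|\xi|\le4\}$ and equal to $1$ on the support of $\vp$. By~\eqref{taub} and~\eqref{symb}, each derivative of
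$$
b_s(\xi)=w_s^{-1}m(2^s\xi)\prod_{i=1}^d\frac{\tilde\vp(\xi_i)}{\widehat\kappa(\xi_i)}
$$
is bounded uniformly in $s$. With $v_s=w_sb_s(2^{-s}D)\delta_sf$, we have $m(D)f=\sum_sK_sv_s$. Put
$$
R_s^*(x)=x+2^{-s}[-1,1]^d,\qquad v_s^*(x)=\max_{R_s^*(x)}|v_s|,\qquad V=\Big(\sum_s(v_s^*)^2\Big)^{1/2}.
$$
By Lemma~\ref{lepeetre}(B), $v_s^*\lesssim w_s\cM_\nu\delta_sf$. Hence $\|V\|_X\lesssim[f]_X$ by (X1).

Fix $\lambda>0$ and let $\Omega=\{V>\lambda\}$. Denote by $F_s$ the set of points $y$ for which $R_s^*(y)\setminus\Omega$ has measure at least $2^{-|s|_1-1}$. For $y\in F_s$,
$$
|v_s(y)|^2\le2^{|s|_1+1}\int_{R_s^*(y)\setminus\Omega}(v_s^*)^2,
$$
and integration in $y$ gives $\int_{F_s}|v_s|^2\le2^{d+1}\int_{\T^d\setminus\Omega}(v_s^*)^2$.

If $\cM\chi_\Omega(x)\le\frac12$ and $y\in R_s(x)$, then $y\in F_s$, because $R_s(x)\subset R_s^*(y)$. Thus, outside a set of measure $\lesssim|\Omega|$, the function $m(D)f$ coincides with $\sum_sK_s(v_s\chi_{F_s})$. By~\eqref{bessel}, used in all variables, and duality,
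$$
\Big\|\sum_sK_s(v_s\chi_{F_s})\Big\|_2^2\lesssim\sum_s\int_{F_s}|v_s|^2\lesssim\int_{\T^d\setminus\Omega}V^2.
$$
Consequently, $|\{|m(D)f|>\lambda\}|\lesssim\Psi_V(\lambda)$, and (X2) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thX}]
Let $\mathbf 1=(1,\dots,1)$ and
$$
f(x)=e^{i(\mathbf 1,x)}T(2x),\qquad\tilde m(\xi)=m\Big(\frac{\xi-\mathbf 1}2\Big).
$$
The frequencies of $f$ have the form $2k+\mathbf 1$, so $f\in\cT^0$. The function $\tilde m$ satisfies~\eqref{symb} with comparable constants, and $\tilde m(D)f(x)=e^{i(\mathbf 1,x)}(m(D)T)(2x)$.

If $\delta_sf\ne0$, then $2^{s_i-1}\le|2k_i+1|\le3\bar k_i$ for all $i$ and some frequency $k$ of $T$. Hence $w_s\le6^{r_1+\dots+r_d}\Lambda$. The map $x\mapsto2x$ preserves the measure on $\T^d$. Therefore, Lemma~\ref{lesyn} and Proposition~\ref{prabs} give
$$
\|m(D)T\|_X\asymp\|\tilde m(D)f\|_X\lesssim[f]_X\lesssim\Lambda\|f\|_X\asymp\Lambda\|T\|_X.
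$$
\end{proof}

\section{Bernstein inequalities for hyperbolic cross polynomials}\label{sec4}

\subsection{Lebesgue spaces}

Along with $T^{(r,\alpha)}$, we consider the mixed Weyl derivative $\partial_1^r\cdots\partial_d^rT$, given by the multiplier $\prod_j(ik_j)^r$. For $r\in\N$, it is the usual mixed derivative.

\begin{theorem}\label{thLp}
Let $d\in\N$, $0<p\le1$, $r>\frac1p-1$, and $\alpha\in\R^d$. Then, for all $N\in\N$,
$$
\sup_{0\ne T\in\cT(N)}\frac{\|T^{(r,\alpha)}\|_p}{\|T\|_p}\asymp
\sup_{0\ne T\in\cT(N)}\frac{\|\partial_1^r\cdots\partial_d^rT\|_p}{\|T\|_p}\asymp N^r,
$$
with constants depending only on $d$, $p$, and $r$. In particular, $B_1(N)\asymp N^r$ for every $r>0$.
\end{theorem}

\begin{proof}
For the lower bounds, take $T(x)=e^{i(Nx_1+x_2+\dots+x_d)}$.

For the upper bounds, choose $\nu<p$ so that $r>\frac1\nu-1$. The space $L_p$ satisfies (X1) by Lemma~\ref{leFS} with $a=p/\nu$ and $b=2/\nu$. It satisfies (X2) because
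$$
\int_0^\infty p\lambda^{p-1}\Psi_f(\lambda)\,d\lambda=\frac2{2-p}\|f\|_p^p.
$$
Each of the two multipliers is a product of sequences of one variable, equal to $c_\pm|k|^r$ for $\pm k\ge1$, with $|c_\pm|=1$, and to $0$ or $1$ at $k=0$. Extend every such sequence by $c_\pm|\xi|^r$ for $\pm\xi\ge\frac12$, and smoothly on $[-\frac12,\frac12]$. The product of the extensions satisfies~\eqref{symb} with $r_i=r$, uniformly in $\alpha$. Now apply Theorem~\ref{thX} with $\Lambda=N^r$.
\end{proof}

\begin{remark}
$(i)$ For $r\notin\N$, the condition $r>\frac1p-1$ is necessary. Indeed, Belinskii and Liflyand~\cite{BL93} showed that, for $0<p<1$ and non-integer $r\le\frac1p-1$, the Bernstein constant for the Weyl derivative of polynomials $t$ of one variable and degree $N$ is not $O(N^r)$. It suffices to consider $T(x)=t(x_1)e^{i(x_2+\dots+x_d)}$.

$(ii)$ Our method does not cover integer $r\le\frac1p-1$. This case can occur only for $p\le\frac12$, and for $d\ge2$ we leave it open.
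\end{remark}

\subsection{Lorentz spaces}

\begin{example}
Let $0<p<2$ and $0<b\le\infty$. The Lorentz space $L_{p,b}(\T^d)$ is $\nu$-admissible for every $\nu\le1$ with $\nu<p$. Condition (X1) follows from Lemma~\ref{leFS} by real interpolation. To check (X2), put $a_l(f)=2^{lp}|\{|f|>2^l\}|$ for $l\in\Z$. Then $\|f\|_{p,b}^p\asymp\|(a_l(f))\|_{\ell_{b/p}}$, and the hypothesis of (X2) gives
$$
a_l(g)\lesssim\sum_{j<l}2^{-(2-p)(l-j)}a_j(f).
$$
Convolution with a geometrically decreasing sequence is bounded in $\ell_{b/p}$, which proves (X2). Hence
$$
\|T^{(r,\alpha)}\|_{p,b}\lesssim N^r\|T\|_{p,b},\qquad T\in\cT(N),\quad r>\big(\tfrac1p-1\big)_+.
$$
This includes weak $L_1$, for all $r>0$.
\end{example}

\subsection{Historical notes}

In~\eqref{known}, the upper bound for $p=\infty$ is due to Babenko~\cite{Ba60}, the matching lower bound to Telyakovskii~\cite{Te64}, and the case $1<p<\infty$ to Mityagin~\cite{Mi62}. The uniform estimate transfers to every translation invariant Banach lattice (cf.~\cite[Remark~2.4]{KT24}), which gives the upper bound in~\eqref{gap}. We are not aware of an earlier improvement of~\eqref{gap}, even for $d=2$. The closest known result is Temlyakov's Nikolskii inequality $\|T\|_\infty\lesssim N\|T\|_1$ for $T\in\cT(N)$, which also contains no logarithm; see~\cite[Ch.~2]{DTU} and~\cite[Ch.~4]{Tem}. For the role of the mixed Bernstein inequality in sampling discretization, see~\cite{DPTT} and the discussion in the recent paper of Dai and Prymak~\cite{DP26}.

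The absorption scheme in lattices is taken from~\cite{KT24}. Its pointwise prototype is Peetre's maximal inequality~\cite{Pe75}. Lemma~\ref{leosc} is a variant of known estimates of differences in spaces of dominating mixed smoothness, cf.~\cite[Ch.~2]{ST87}. The passage to the small exponent $\nu$ in Proposition~\ref{prabs} is a device of Str\"omberg and Torchinsky~\cite{StT89}. The proof of Lemma~\ref{lesyn} follows the distribution function arguments of~\cite{FS72} and~\cite{CF80}.

We believe that Proposition~\ref{prker} and Theorem~\ref{thS} are new. In one parameter, they are related to Str\"omberg's local oscillations~\cite{St79}, which disregard a small portion of each cube, and to the adapted Haar functions of Coifman, Jones, and Semmes~\cite{CJS89}. The iteration in Lemma~\ref{lefill} is von Neumann's method of alternating projections, and the thresholds $\eta^{\#U}$ resemble the ``fat faces'' in the theory of high-dimensional expanders~\cite{EK16}. Estimates in $L_1$ that rest on a nonlinear choice of test functions are familiar from the work of Bourgain and Brezis~\cite{BB03}.

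\section{Applications}\label{sec5}

\subsection{Littlewood--Paley inequalities and de la Vall\'ee Poussin sums}

The Littlewood--Paley theorem fails in $L_1$. Also, for $d\ge2$, the hyperbolic de la Vall\'ee Poussin operators $V_n=\sum_{|s|_1\le n}\delta_s$ are not uniformly bounded in $L_1$, see~\cite[Ch.~2]{DTU}. On the outer layers of a hyperbolic cross, both estimates are nevertheless valid.

\begin{corollary}\label{corLP}
Let $0<p\le1$ and $r>\frac1p-1$. Then, for all $T\in\cT(N)$ and $n\in\Z_+$,
$$
\Big\|\Big(\sum_s4^{r|s|_1}|\delta_sT|^2\Big)^{1/2}\Big\|_p\lesssim N^r\|T\|_p,\qquad
\|T-V_nT\|_p\lesssim\Big(\frac N{2^n}\Big)^r\|T\|_p.
$$
In particular, if $N\lesssim2^n$, then
$$
\Big\|\Big(\sum_{|s|_1\ge n}|\delta_sT|^2\Big)^{1/2}\Big\|_p+\|V_nT\|_p\lesssim\|T\|_p.
$$
\end{corollary}

\begin{proof}
The functions $m=\sum_sc_s2^{r|s|_1}\vp_s$ with $|c_s|\le1$ satisfy~\eqref{symb} uniformly, with $r_i=r$. By Theorem~\ref{thX}, $\|m(D)T\|_p\lesssim N^r\|T\|_p$. For the first estimate, take independent random signs $c_s$ and use Khintchine's inequality. For the second, take $c_s=2^{r(n-|s|_1)}$ if $|s|_1>n$, and $c_s=0$ otherwise.
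\end{proof}

\subsection{Inverse theorems of approximation}

For $f\in L_1(\T^d)$, let $\cE_N(f)$ be the distance in $L_1$ from $f$ to $\cT(N)$. For $l\in\N$ and $h\in\R^d$, let $\Delta_h^l$ be the mixed difference, that is, the product over $j$ of the $l$th differences with step $h_j$ in the $j$th variable. The derivative $f^{(r,\alpha)}$ is understood in the sense of distributions. By Theorem~\ref{thLp}, the inverse theorems in $L_1$ have the same form as in one variable.

\begin{corollary}
Let $f\in L_1(\T^d)$ and $n\in\Z_+$.

\smallskip

\noindent{\rm (A)} If $r>0$ and $\sum_j2^{rj}\cE_{2^j}(f)<\infty$, then $f^{(r,\alpha)}\in L_1(\T^d)$ and
$$
\cE_{2^n}(f^{(r,\alpha)})\lesssim\sum_{j=n}^\infty2^{rj}\cE_{2^j}(f).
$$

\noindent{\rm (B)} If $l\in\N$ and $|h_1\cdots h_d|\le2^{-n}$, then
$$
\|\Delta_h^lf\|_1\lesssim2^{-ln}\Big(\|f\|_1+\sum_{j=0}^n2^{lj}\cE_{2^j}(f)\Big).
$$
\end{corollary}

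\begin{proof}
Let $T_j\in\cT(2^j)$ be a polynomial of best approximation to $f$. By Theorem~\ref{thLp},
$$
\|(T_{j+1}-T_j)^{(r,\alpha)}\|_1\lesssim2^{rj}\cE_{2^j}(f).
$$
Hence the series $f-T_n=\sum_{j\ge n}(T_{j+1}-T_j)$ still converges in $L_1$ after termwise differentiation, which proves (A). For (B), note that
$$
\|\Delta_h^lf\|_1\le2^{dl}\cE_{2^n}(f)+|h_1\cdots h_d|^l\,\|\partial_1^l\cdots\partial_d^lT_n\|_1,
$$
and apply Theorem~\ref{thLp} to each term of $T_n=T_0+\sum_{j<n}(T_{j+1}-T_j)$.
\end{proof}

\appendix

\section{Maximal inequalities}

The first lemma is the inequality of Fefferman and Stein~\cite{FS71}, applied to periodic functions in one variable at a time.

\begin{lemma}\label{leFS}
If $1<a,b<\infty$, then
$$
\Big\|\Big(\sum_j(\cM f_j)^b\Big)^{1/b}\Big\|_{L_a(\T^d)}\lesssim\Big\|\Big(\sum_j|f_j|^b\Big)^{1/b}\Big\|_{L_a(\T^d)}.
$$
\end{lemma}

The second lemma is Peetre's inequality~\cite{Pe75}; see also~\cite{ST87}. We recall its proof.

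\begin{lemma}\label{lepeetre}
Let $0<\nu\le1$ and $s\in\Z_+^d$, and let $g$ be a trigonometric polynomial whose frequencies satisfy $|k_i|\le2^{s_i+1}$, $i=1,\dots,d$. Then, for all $x,y\in\R^d$, the following estimates hold.

\smallskip

\noindent{\rm (A)} $|g(y)|\lesssim\rho_s(x-y)^{1/\nu}\cM_\nu g(x)$.

\smallskip

\noindent{\rm (B)} If $b\in C^\infty(\R^d)$ is supported in $[-4,4]^d$, then
$$
|b(2^{-s}D)g(y)|\lesssim\rho_s(x-y)^{1/\nu}\cM_\nu g(x),
$$
where the constant depends on $b$ only through bounds for finitely many of its derivatives. In particular, $|\partial^\gamma g|\lesssim2^{(s,\gamma)}\cM_\nu g$ for each fixed $\gamma$.
\end{lemma}

\begin{proof}
Fix $x$ and put $g^*=\sup_y|g(y)|\rho_s(x-y)^{-1/\nu}<\infty$. We have
$$
b(2^{-s}D)g(y)=\int_{\R^d}\check b(z)\,g(y-2^{-s}z)\,dz,
$$
where the inverse Fourier transform $\check b$ decays rapidly. Therefore,
\begin{equation}\label{wber}
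|b(2^{-s}D)g(y)|\lesssim\rho_s(x-y)^{1/\nu}g^*,
\end{equation}
and (B) follows from (A).

To prove (A), first let $d=1$. Take $0<h<1$, and let $I$ be the interval of radius $h2^{-s}$ centered at $y$. Using~\eqref{wber} with $b(\xi)=i\xi$ on $[-2,2]$, we get
$$
|g(y)|\le\min_I|g|+h2^{-s}\max_I|g'|\le C\rho_s(x-y)^{1/\nu}\big(h^{-1/\nu}\cM_\nu g(x)+hg^*\big),
$$
with $C$ independent of $h$. For small $h$, this gives $g^*\lesssim\cM_\nu g(x)$. For $d>1$, apply this estimate, raised to the power $\nu$, in the variables $1,\dots,d$ in turn.
\end{proof}

\end{document}
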